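\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\bN}{\overline N}
\newcommand{\bu}{\mathbf u}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\im}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}

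\title{\textbf{Lieb Ferrimagnetism at Positive Temperature\\ for Every Repulsion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the half-filled repulsive Hubbard model on a connected periodic bipartite lattice whose two sublattices have different densities. By Lieb's theorem, its ground states are ferrimagnetic. We prove that in dimensions $d\ge3$, and for every $U>0$, the model is spontaneously magnetized at all sufficiently low positive temperatures. The magnetization converges to Lieb's value as the temperature tends to zero. As a consequence, the attractive model on the same lattices has superconducting equilibrium states for every coupling and every density in the flat-band interval.

The proof has two parts. We first show, in every dimension, that all ergodic ground states have the same sublattice magnetizations up to a rotation. We then use a Lee--Yang theorem with complex transverse fields to carry this local information to all length scales. Neither spatial reflection positivity nor an expansion in $U$ or $1/U$ is needed. The method gives no explicit bound on the Curie temperature.
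\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background and purpose}

Lieb's theorem \cite{Lieb} is one of the few results on itinerant magnetism that hold at every interaction strength. On a connected bipartite graph with sublattices $A$ and $B$, the ground states of the half-filled repulsive Hubbard model have total spin $\bigl||A|-|B|\bigr|/2$. When this number is extensive, Shen, Qiu, and Tian \cite{SQT} showed that the ground states have ferrimagnetic long-range order. Like the flat-band ferromagnetism of Mielke and Tasaki \cite{MT}, these results concern zero temperature; see \cite{Tasaki} for an account. In one and two dimensions, thermal fluctuations destroy the order \cite{KT}. Our purpose is to prove that in three or more dimensions they do not.

The classical route to such a statement is the infrared bound \cite{DLS}. It requires a spatial reflection positivity that is not available here. Two recent works go beyond this restriction. The quantum Heisenberg ferromagnet was shown in \cite{OpenAI} to be spontaneously magnetized at low temperature for $d\ge3$. Mishra and Senthilkumar \cite{MS} proved N\'eel order for the half-filled Hubbard model on $\Z^d$ at sufficiently large $U/t$. Their result covers the ground state for $d\ge2$, with the input \cite{Chadha} when $d=2$, and low positive temperatures for $d\ge4$. It starts from a comparison with the Heisenberg antiferromagnet and is therefore tied to strong coupling.

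For a general value of $U$ there is no spin model to compare with, the ground states are not explicit, and no small parameter is present apart from the temperature. Moreover, Lieb's theorem does not exclude states of smaller magnetization whose excess energy is subextensive. Such states could dominate at every positive temperature, and at $U=0$ they do. We know of no earlier theorem that gives magnetic order at positive temperature in a Hubbard model for all $U>0$.

Our main tool is the Lee--Yang property. For quantum spins it is due to Asano \cite{Asano} and to Suzuki and Fisher \cite{SF}, and complex transverse fields were treated by Dunlop \cite{Dunlop}. Rayudu, Misawa, Zhao, and Takahashi \cite{RMZT} proved it for a class of fermion systems that includes ours, and a form with transverse sources appears in \cite[Lemma~2.3]{MS}. Miyao \cite{Miyao} used the fermionic theorem to prove analyticity of the limiting Hubbard pressure and to turn pressure estimates at real fields into estimates on derivatives. We use both of these techniques. The Lee--Yang property usually serves to exclude phase transitions in a field. Here it yields a transition at zero field.

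\subsection{Hubbard Hamiltonian on a periodic bipartite lattice}

Let $\cA$ and $\cB$ be disjoint finite sets. A site is a pair $x=(r,\alpha)$, where $r\in\Z^d$ labels a cell and $\alpha\in\cA\cup\cB$. Put $\eta_x=1$ for $\alpha\in\cA$ and $\eta_x=-1$ for $\alpha\in\cB$. Throughout the paper we make the following assumptions.
\begin{enumerate}[label=(H\arabic*)]
\item The amplitudes $t_{xy}=t_{yx}$ are real, of finite range, and invariant under $\Z^d$. They vanish unless $\eta_x\eta_y=-1$.
\item The graph of nonzero amplitudes is connected.
\item $U>0$ and $\nu:=(|\cA|-|\cB|)/2>0$.
\end{enumerate}
The standard example is the three-dimensional Lieb lattice, formed by the vertices and edge midpoints of $\Z^3$. It has $\nu=1$.

Let $\Lambda=(\Z/L\Z)^d$ be a large torus of cells. On the fermionic Fock space over its sites, set $E_{xy}=\sum_\sigma c^*_{x\sigma}c_{y\sigma}$, $n_x=E_{xx}$, and
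\begin{equation}\label{eq:H}
 H_\Lambda=K_\Lambda+\frac U2\sum_x(n_x-1)^2,
 \qquad K_\Lambda=-\sum_{x,y}t_{xy}E_{xy}.
\end{equation}
This is the Hubbard Hamiltonian at chemical potential $U/2$, where the mean density is one electron per site. Let $S_x=(S^1_x,S^2_x,S^3_x)$ be the electron spin. For each cell define
\[
 N^A_r=\sum_{\alpha\in\cA}S_{(r,\alpha)},\qquad
 N^B_r=-\sum_{\alpha\in\cB}S_{(r,\alpha)},\qquad
 M_r=N^A_r-N^B_r,\qquad N_r=N^A_r+N^B_r.
\]
Thus $M_r$ is the uniform and $N_r$ the staggered magnetization. A set of cells as a subscript denotes a sum of translates. Inside a translation-invariant state we omit $r$.

\subsection{Pressures and ground states}

Define
\[
 p^{\rm st}_\beta(h)=\lim_{L\to\infty}\frac1{\beta|\Lambda|}
 \log\Tr e^{-\beta(H_\Lambda-hN^1_\Lambda)},
\]
and define $p^{\rm un}_\beta(h)$ in the same way with $M^1_\Lambda$ in place of $N^1_\Lambda$. The spontaneous magnetizations $m^{\rm st}(\beta)$ and $m^{\rm un}(\beta)$ are the right derivatives of these convex functions at $h=0$.

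Let $e(\omega)$ be the energy per cell of a translation-invariant state $\omega$ of the infinite system, and let $e_0$ be its minimum. We write $\cG$ for the set of minimizers and call them ground states. We use the following standard facts \cite{AM,BR,BP}. The set $\cG$ is weakly compact, and each of its elements is a mixture of ergodic elements of $\cG$. In an ergodic state, spatial averages of even local observables converge in mean square to their expectations. The pressure and the ground-state energy per cell are given by the variational principle. In particular, $m^{\rm st}(\beta)$ and $m^{\rm un}(\beta)$ are the maxima of $\omega(N^1)$ and $\omega(M^1)$ over the translation-invariant equilibrium states at zero field. As $\beta\to\infty$, all limit points of such states belong to $\cG$.

We also need a convention. Consider a sequence of uniformly bounded triples of self-adjoint operators whose commutators tend to zero in norm, and any sequence of states. Along a subsequence, the mixed moments converge to those of a compactly supported probability measure on $\R^3$. We call this measure a \emph{limit law}.

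\subsection{Main theorems}

Set $m_0=\max_{\omega\in\cG}\omega(N^1)$.

\begin{thm}[Ferrimagnetism at positive temperature]\label{thm:main}
Assume \textup{(H1)--(H3)} and let $d\ge3$. Then
\[
 \lim_{\beta\to\infty}m^{\rm un}(\beta)=\nu,
 \qquad
 \lim_{\beta\to\infty}m^{\rm st}(\beta)=m_0\ge\nu.
\]
In particular, both spontaneous magnetizations are strictly positive for all sufficiently large finite $\beta$.
\end{thm}

The proof is completed in Section~\ref{sec:assembly}. It rests on the following infinite-volume form of Lieb's theorem, proved in Section~\ref{sec:rigidity}.

\begin{thm}[Rigidity of the ground-state magnetization]\label{thm:rigid}
Assume \textup{(H1)--(H3)} and let $d\ge1$. Then $m_0\ge\nu$, and for every ergodic $\omega\in\cG$ there is a unit vector $n\in\R^3$ such that
\[
 \omega(M)=\nu\,n,\qquad \omega(N)=m_0\,n.
\]
\end{thm}

On these lattices, the ground states of the attractive model have off-diagonal long-range order \cite{SQ}. Theorem~\ref{thm:main} gives a counterpart at positive temperature.

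\begin{cor}[Flat-band superconductivity]\label{cor:sc}
Let $d\ge3$, replace $U$ by $-U$ in \eqref{eq:H}, and fix $\varrho\in(2|\cB|,2|\cA|)$. For every sufficiently large $\beta$ there is a translation-invariant equilibrium state $\omega_\beta$ with $\varrho$ electrons per cell, and these states satisfy
\[
 \lim_{\beta\to\infty}\sum_{\alpha}
 \omega_\beta\bigl(c^*_{(0,\alpha)\uparrow}c^*_{(0,\alpha)\downarrow}\bigr)
 =\frac{m_0}{2\nu}\sqrt{(\varrho-2|\cB|)(2|\cA|-\varrho)}>0.
\]
\end{cor}

\begin{rem}[Range of validity]
The conditions $d\ge3$ and $U>0$ cannot be relaxed. For $d\le2$ there is no magnetic order at positive temperature, and for $U=0$ the pressure is analytic in $h$. Our proof uses compactness, so it does not estimate the Curie temperature.
\end{rem}

\subsection{Possible extensions}

The proof that $m^{\rm st}(\beta)\to m_0$ uses the imbalance $\nu>0$ only through one consequence: $|\omega(N)|$ has the same positive value in all ergodic ground states. It would apply to the cubic lattice at any coupling for which this property could be verified. We do not verify it there, since our proof of Theorem~\ref{thm:rigid} relies on the conserved quantity $M$. The ferromagnets of Mielke and Tasaki are not covered either, because the Lee--Yang theorem used below requires a bipartite lattice at half filling.

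\subsection{Strategy and outline}

The argument has four stages.

First, switching off the interaction on suitable space-time sets generates all the local spin observables that we need. Lieb's positivity therefore survives, to first order, under such perturbations of either sign. Together with the Lee--Yang theorem, this proves Theorem~\ref{thm:rigid}.

Second, suppose that the order is lost at arbitrarily low temperatures. Then a small field $h$ can be tuned so that the staggered magnetization is just below $m_0$. We probe the corresponding Gibbs state with weak equal-time fields of varying direction. The Lee--Yang property shows that the cost of a small twist is a Dirichlet form. It also shows that the local magnetization keeps the length $m_0$ under the twist.

Third, these two facts allow an induction over scales. It shows that twists on the scale $R$ cost at least of order $R^{d-5/2}$. For $d\ge3$ this grows, so the field $h$, which fixes the direction on the largest scales, fixes it on all scales.

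Finally, we let $\beta\to\infty$. The Lee--Yang property forces the limiting distribution of the direction to have a smooth density, in contradiction with the third stage.

Section~\ref{sec:LY} collects the finite-volume positivity statements, and Section~\ref{sec:rigidity} treats the ground states. Sections~\ref{sec:twist}, \ref{sec:scales}, and~\ref{sec:assembly} contain the last three stages. One expansion is deferred to the appendix. Unless stated otherwise, constants $C$ depend only on the model.

\section{Lee--Yang zeros and spin-reflection positivity}\label{sec:LY}

This section provides the two structural properties of the model on which everything else depends. Both are essentially known, and we include short proofs of the precise forms that we need. Put
\[
 \psi^\pm_x=\eta_x(S^1_x\pm\im S^2_x),\qquad
 \Pi_{x\uparrow}=\psi^+_x\psi^-_x,\qquad
 \Pi_{x\downarrow}=\psi^-_x\psi^+_x.
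\]
The $\Pi_{x\sigma}$ are projections, and $\Pi_x:=\Pi_{x\uparrow}+\Pi_{x\downarrow}=1-(n_x-1)^2$. Dropping a constant, we write from now on
\[
 H_\Lambda=K_\Lambda-\frac U2\sum_{x,\sigma}\Pi_{x\sigma}.
\]

\subsection{Zero-free traces}

For $v\in\CC^3$ let $v^\pm=(v^1\mp\im v^2)/2$, so that
\[
 \eta_x\,v\cdot S_x=v^+\psi^+_x+v^-\psi^-_x+\eta_xv^3S^3_x.
\]
We call $v$ \emph{admissible} if $\re v^\pm\ge0$ and $v^3\in\R$, and \emph{planar} if $v^3=0$. The next proof combines the indefinite form used in \cite{RMZT} with a contraction in the manner of \cite{Asano,LS}.

\begin{lem}[Lee--Yang property]\label{lem:LY}
Let $W$ be a finite product of factors of the following kinds: $e^{sK_\Lambda}$ with $s\in\R$; $\exp(\sum_x\eta_xv_x\cdot S_x)$ with all $v_x$ admissible; and $e^{s\Pi_{x\sigma}}$ with $s\ge0$. Suppose that one factor is $e^{\delta N^1_\Lambda}$ with $\delta>0$. Then $\Tr W\ne0$. If $W=W_1W_2$ is a splitting between two factors, then
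\begin{equation}\label{eq:ratio}
 \re\frac{\Tr W_1\psi^\pm_xW_2}{\Tr W}\ge0.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that the third kind is absent. Then $\Tr W=\det(1+G)$, where $G$ is the product of the corresponding one-particle matrices $e^k$. Let $J=\eta\otimes\sigma^1$, with $\sigma^1$ the first Pauli matrix. For a hopping factor, (H1) gives $Jk+k^*J=0$. For a field factor, $Jk+k^*J$ is diagonal with entries $2\re v_x^\mp\ge0$. Hence $e^{k^*}Je^k\ge J$ for each factor, with strict inequality for $e^{\delta N^1_\Lambda}$. Thus $G^*JG>J$, and $-1$ is not an eigenvalue of $G$.

We continue by induction on the number of factors of the third kind. Consider one of them, say $1+\gamma\psi^+_x\psi^-_x$ with $\gamma\ge0$, and replace it by
\[
 e^{z\psi^+_x}e^{z\psi^-_x}=1+z(\psi^+_x+\psi^-_x)+z^2\psi^+_x\psi^-_x.
\]
The trace becomes a polynomial $a_0+a_1z+a_2z^2$ with no zero in $\re z\ge0$. It therefore equals $a_0(1+r_1z)(1+r_2z)$, where $a_0\ne0$ and each $r_j$ is zero or has positive real part. The product $r_1r_2$ is not a negative real number, so
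\[
 \Tr W=a_0+\gamma a_2=a_0(1+\gamma r_1r_2)\ne0.
\]
Finally, inserting $e^{z\psi^\pm_x}=1+z\psi^\pm_x$ between $W_1$ and $W_2$ gives a nonzero trace whenever $\re z\ge0$. This implies \eqref{eq:ratio}.
\end{proof}

\subsection{Differentiability of the pressure}

For real planar vectors $h_A,h_B$, define
\[
 q(h_A,h_B)=\max_{\omega\in\cG}\,\omega(h_A\cdot N^A+h_B\cdot N^B).
\]

\begin{lem}[Analyticity in a half-plane of fields]\label{lem:analytic}
The function $p^{\rm st}_\beta$ is real analytic on $(0,\infty)$. The function $q$ is real analytic on $\{h^1_A>0,\ h^1_B>0\}$, and $\partial q/\partial h_B^1\ge0$ there.
\end{lem}

\begin{proof}
We use a normal-family argument, as in \cite{Miyao}. Let $p_{\Lambda,\beta}(h_A,h_B)$ be the finite-volume pressure with these two sublattice fields. By Lemma~\ref{lem:LY}, the Trotter formula, and Hurwitz's theorem, the partition function has no zero when the four variables $h_A^\pm,h_B^\pm$ have positive real parts. By \eqref{eq:ratio}, the four partial derivatives of $p_{\Lambda,\beta}$ have nonnegative real parts on this domain. They are bounded by $C$ at real fields. By Carath\'eodory's inequality they are locally bounded, uniformly in $\Lambda$ and $\beta$. The same reasoning applies to
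\[
 \varepsilon^{-1}\bigl(p_{\Lambda,\beta}(\varepsilon h_A,\varepsilon h_B)-p_{\Lambda,\beta}(0,0)\bigr),
\]
uniformly in $\varepsilon>0$. At real fields this function tends to $q$ when we let $L\to\infty$, $\beta\to\infty$, and $\varepsilon\to0$, in this order. Vitali's theorem gives all the assertions.
\end{proof}

\subsection{The positive cone}

A \emph{word} is a finite product of operators $e^{sK_\Lambda}$, $s\in\R$, and $\psi^\pm_x$. Let
\[
 \mathcal H_\nu=\ker(M^1_\Lambda-\nu|\Lambda|).
\]
The following is a form of Lieb's spin-reflection positivity \cite{Lieb}.

\begin{lem}[Positivity of words]\label{lem:cone}
Every word has nonnegative trace. If $T$ is a limit of nonnegative combinations of words and commutes with $M^1_\Lambda$, then $\|T\|=\|T|_{\mathcal H_\nu}\|$.
\end{lem}

\begin{proof}
Let $d_x$ be spinless fermions on the same sites. Consider the Hilbert--Schmidt space of operators $\Psi$ on their Fock space, and let $\Theta$ be conjugation by the parity. The formulas
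\[
 c_{x\uparrow}\Psi=d_x\Psi,\qquad c_{x\downarrow}\Psi=\eta_x\Theta(\Psi)d_x
\]
realize the electron Fock space. With $k=-\sum t_{xy}d^*_xd_y$, they give
\[
 K_\Lambda\Psi=k\Psi+\Psi k,\qquad
 \psi^+_x\Psi=d^*_x\Theta(\Psi)d_x,\qquad
 \psi^-_x\Psi=d_x\Theta(\Psi)d^*_x.
\]
We remove $\Theta$ from these formulas by conjugating with $e^{\im\pi M^3_\Lambda}$ on the subspace $\Theta=-1$. Every word then acts as $\Psi\mapsto V\Psi V^*$, and its trace is $|\Tr V|^2$.

It follows that $T^*T$ preserves positive semidefinite matrices. By the Perron--Frobenius theorem, its largest eigenvalue has an eigenvector $\Psi\ge0$, and this vector is not orthogonal to the identity matrix $I$. Since $(\psi^+_x+\psi^-_x)I=I$ for all $x$, we have $I\in\mathcal H_\nu$. The projection of $\Psi$ onto $\mathcal H_\nu$ is therefore a nonzero eigenvector with the same eigenvalue.
\end{proof}

\section{Rigidity of the ground-state magnetization}\label{sec:rigidity}

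Here we prove Theorem~\ref{thm:rigid}. The main step extends Lemma~\ref{lem:cone}, to first order, to perturbations that do not preserve the cone. This is where connectedness and the strict inequality $U>0$ enter.

\subsection{Observables generated by the interaction}

Let $\mathfrak R_0$ be the real unital algebra generated by all $\Pi_x$ and by the operators $E_{xy}+E_{yx}$ with $t_{xy}\ne0$. Its elements are rotation invariant. Let $\mathfrak R$ be the real algebra obtained by adjoining all $\Pi_{x\sigma}$.

\begin{lem}[Exchange and current operators]\label{lem:algebra}
For all sites, $S_x\cdot S_y\in\mathfrak R_0$. For $x\ne y$, $\im(S_x\times S_y)^3\in\mathfrak R$.
\end{lem}

\begin{proof}
For distinct $x,y,z$ we have $[E_{xy}\pm E_{yx},E_{yz}+E_{zy}]=E_{xz}\mp E_{zx}$. Following a self-avoiding path, we see that for any $x\ne y$ one of the operators $E_{xy}\pm E_{yx}$ lies in $\mathfrak R_0$. Now use
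\[
 \Pi_x\Pi_y(E_{xy}\pm E_{yx})^2\Pi_x\Pi_y=\pm(\Pi_x\Pi_y-4S_x\cdot S_y),
 \qquad S_x\cdot S_x=\tfrac34\Pi_x.
\]
The second assertion follows from $2S^3_x=\Pi_{x\uparrow}-\Pi_{x\downarrow}$ and $[S_x\cdot S_y,S^3_x]=\im(S_x\times S_y)^3$.
\end{proof}

We fix a small time $s>0$, depending only on the model and specified in Appendix~\ref{app}. For $0\le\tau\le s$ and even local $O$, the series $O(\tau)=e^{\tau\ad_H}(O)$ then converges in the quasi-local algebra.

A \emph{mask} is a finite union $E$ of sets $\{(x,\sigma)\}\times I$, where $I\subset[0,s]$ is an interval. It is \emph{symmetric} if it is invariant under the exchange of the two values of $\sigma$. The perturbation
\[
 V_E(\tau)=\frac U2\sum_{x,\sigma}1_E(x,\sigma,\tau)\,\Pi_{x\sigma}
\]
switches off the interaction on $E$. Let $\cU_E$ be the time-ordered exponential of $-H_\Lambda-V_E(\tau)$ over $[0,s]$. Expanding in the interaction gives
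\begin{equation}\label{eq:dyson}
 \cU_E=\int 1_{\{\xi\cap E=\varnothing\}}\,W_\xi\,d\xi.
\end{equation}
Here $\xi$ runs over finite sets of points $(x,\sigma,\tau)$, $d\xi$ is a positive measure, and $W_\xi$ is a word. Let $Y_E$ be the infinite-volume limit of $e^{sH_\Lambda}\cU_E$. It is the time-ordered exponential of $-e^{\tau\ad_H}(V_E(\tau))$.

\begin{lem}[Masks generate the algebras]\label{lem:span}
The norm-closed real span of the $Y_E$ contains $\mathfrak R$. The closed real span of the $Y_E$ with $E$ symmetric contains $\mathfrak R_0$.
\end{lem}

\begin{proof}
Take $s>\tau_1>\dots>\tau_k>0$ and $E_j=\{(x_j,\sigma_j)\}\times[\tau_j,\tau_j+\delta]$. For small $\delta$ the time intervals are disjoint, so $Y$ of a union of these masks is the ordered product of the $Y_{E_j}$. The span therefore contains $\prod_j(1-Y_{E_j})$. Dividing by $(U\delta/2)^k$ and letting $\delta\to0$, we obtain
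\[
 \Pi_{x_1\sigma_1}(\tau_1)\cdots\Pi_{x_k\sigma_k}(\tau_k).
\]
Differentiate in any subset of the times and then let all times tend to zero. This shows that the closed span contains the real unital algebra generated by the $\Pi_{x\sigma}$ and the $[H,\Pi_{x\sigma}]$. With symmetric masks we obtain the same statement for the $\Pi_x$.

Put $P_x=2\Pi_x-1$. Conjugation by $P_x$ reverses the sign of $c_{x\sigma}$ and fixes the other fermions. Hence $K_x:=\frac12[H,P_x]P_x$ is the sum of the hopping terms at $x$, and
\[
 \tfrac12(K_x-P_yK_xP_y)=-t_{xy}(E_{xy}+E_{yx}),\qquad y\ne x.\qedhere
\]
\end{proof}

\subsection{First-order stability of positivity}

Let $O$ be self-adjoint, and suppose that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $O\in\mathfrak R_0$, in which case we put $\zeta=1$;
\item $O\in\im\mathfrak R$, in which case we put $\zeta=\im$.
\end{enumerate}
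Both algebras are invariant under $\ad_H$. Given $\delta>0$, Lemma~\ref{lem:span} therefore provides masks $E_1,\dots,E_J$, symmetric in case (a), and real numbers $c_j$ such that
\begin{equation}\label{eq:approx}
 \Bigl\|\int_0^sO(\tau)\,d\tau-\zeta\sum_{j=1}^Jc_jY_{E_j}\Bigr\|\le\delta.
\end{equation}
Write $E_j+r$ for the translated mask, and define
\begin{equation}\label{eq:T}
 \phi_r(\xi)=\sum_jc_j1_{\{\xi\cap(E_j+r)=\varnothing\}},\qquad
 T=\int\prod_{r\in\Lambda}\bigl(1+\lambda\zeta\phi_r(\xi)\bigr)\,W_\xi\,d\xi.
\end{equation}

\begin{lem}[Factorization]\label{lem:factor}
For all sufficiently small $\lambda>0$ and all sufficiently large $L$,
\[
 T=e^{-s(H_\Lambda-\lambda O_\Lambda)}X,\qquad
 \|X\|,\ \|X^{-1}\|\le e^{3\lambda\delta|\Lambda|}.
\]
\end{lem}

The proof is given in Appendix~\ref{app}. Part (b) of the next proposition is a diamagnetic inequality. Phases in a positive path representation are also used in \cite[Section~4]{MS} to bound spin currents.

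\begin{prop}[Ground-state expectations]\label{prop:first}
In case \textup{(a)}, the maximum of $\omega(O)$ over $\cG$ is attained at a state with $\omega(M^1)=\nu$. In case \textup{(b)}, $\omega(O)=0$ for every $\omega\in\cG$.
\end{prop}

\begin{proof}
Put $H_\lambda=H_\Lambda-\lambda O_\Lambda$ and $o_*=\max_\cG\omega(O)$. As $L\to\infty$, the lowest eigenvalue of $H_\lambda$ per cell tends to a limit that is at most $e_0-\lambda o_*$.

In case (a), the weights in \eqref{eq:T} are positive for small $\lambda$. By \eqref{eq:dyson}, $T$ is a linear combination of operators $\cU_E$ with $E$ symmetric. Thus $T$, $H_\lambda$, and $X$ commute with $M^1_\Lambda$. Lemmas~\ref{lem:cone} and~\ref{lem:factor} give
\[
 \|e^{-sH_\lambda}\|\le e^{6\lambda\delta|\Lambda|}\,
 \|e^{-sH_\lambda}|_{\mathcal H_\nu}\|.
\]
Take a lowest eigenvector of $H_\lambda$ in $\mathcal H_\nu$, average its state over translations, and pass to a limit point $\omega$ as $L\to\infty$. Then $\omega(M^1)=\nu$ and
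\[
 e(\omega)-\lambda\omega(O)\le e_0-\lambda o_*+6\lambda\delta/s.
\]
Hence $\omega(O)\ge o_*-6\delta/s$ and $e(\omega)\le e_0+O(\lambda)$. It remains to take limit points as $\lambda\to0$ and then as $\delta\to0$.

In case (b), the weights have modulus at most $e^{C'\lambda^2|\Lambda|}$, where $C'$ depends on the $c_j$. Since words have nonnegative trace,
\[
 \Tr(T^*T)^k\le e^{2kC'\lambda^2|\Lambda|}\Tr e^{-2ksH_\Lambda}.
\]
Let $k\to\infty$ and use Lemma~\ref{lem:factor}. We obtain $s\lambda o_*\le3\lambda\delta+C'\lambda^2$, and therefore $o_*\le0$. The same argument applies to $-O$.
\end{proof}

\subsection{Proof of the rigidity theorem}

For $b$ a power of two, define the block spin
\[
 \bN_r=b^{-d}\sum_{r'\in r+[0,b)^d}N_{r'},\qquad
 |\bN_r|^2=\sum_{j=1}^3(\bN_r^j)^2.
\]

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
\emph{Step 1: the two sublattices are collinear.}
By Lemma~\ref{lem:algebra}, Proposition~\ref{prop:first}, and the rotation invariance of $\cG$, we have $\omega(S_x\times S_y)=0$ for all $\omega\in\cG$ and $x\ne y$. For ergodic $\omega$, averaging over the sites gives $\omega(N^A)\times\omega(N^B)=0$. Thus
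\[
 \omega(N^A)=v_An,\qquad\omega(N^B)=v_Bn
\]
for some unit vector $n$ and some $v\in\R^2$. Let $V$ be the closure of the set of all $v$ that occur. It is compact and symmetric, and rotation invariance gives
\[
 q(h_A,h_B)=\max_{v\in V}|v_Ah_A+v_Bh_B|.
\]

\step{Step 2: the set $V$ lies on a line.}
Suppose that $V$ spans $\R^2$. The centred ellipse of least area containing $V$ has the form $\{v:|v_Ah_A+v_Bh_B|\le1\}$, with $h_A,h_B$ planar and linearly independent. After a common rotation of these vectors we may assume $h^1_A,h^1_B>0$. By John's theorem \cite{John}, the ellipse touches $V$ at two linearly independent points $v$ and $v'$.

At $(h_A,h_B)$, the two corresponding functions in the maximum touch $q$ from below. Their gradients are $(v_An,v_Bn)$ and $(v_A'n',v_B'n')$, where $n,n'$ are unit vectors. By Lemma~\ref{lem:analytic} the gradients coincide. Then $v'=\pm v$, a contradiction. Consequently, $\omega(M)$ and $\omega(N)$ satisfy a nontrivial linear relation whose coefficients do not depend on $\omega\in\cG$.

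\step{Step 3: identification of the relation.}
For $h>0$, the Trotter formula shows that Lemma~\ref{lem:cone} applies to $\exp(-H_\Lambda+hN^1_\Lambda)$. Thus $H_\Lambda-hN^1_\Lambda$ has a lowest eigenvector in $\mathcal H_\nu$. Average over translations, let $L\to\infty$, and then let $h\downarrow0$. We obtain $\omega_+\in\cG$ with
\[
 \omega_+(M^1)=\nu,\qquad\omega_+(N^1)=m_0.
\]
This state attains the maximum that defines $q(e_1,e_1)$. By Lemma~\ref{lem:analytic}, the first component of $\omega_+(N^B)$ is nonnegative, which means that $m_0\ge\nu$. Evaluating the relation of Step~2 at $\omega_+$, we find
\begin{equation}\label{eq:relation}
 m_0\,\omega(M)=\nu\,\omega(N),\qquad\omega\in\cG.
\end{equation}

\step{Step 4: the length.}
Apply Proposition~\ref{prop:first} to $O=-|\bN_0|^2\in\mathfrak R_0$. The minimum of $\omega(|\bN_0|^2)$ over $\cG$ is attained at a state with $\omega(M^1)=\nu$. By \eqref{eq:relation}, this state has $\omega(N^1)=m_0$. Hence
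\[
 \omega(|\bN_0|^2)\ge m_0^2\qquad\text{for all }\omega\in\cG.
\]
For ergodic $\omega$, letting $b\to\infty$ gives $|\omega(N)|\ge m_0$. The opposite inequality follows from the definition of $m_0$ and rotation invariance. Together with \eqref{eq:relation}, this proves the theorem.
\end{proof}

\begin{cor}[Uniform length of block spins]\label{cor:length}
As $b\to\infty$,
\[
 \delta_b:=\max_{\omega\in\cG}\,\omega\bigl((|\bN_0|^2-m_0^2)^2\bigr)\longrightarrow0.
\]
\end{cor}

\begin{proof}
Fix a unit vector $e$. The operators $e\cdot N_r$ commute, so by convexity $\omega((e\cdot\bN_0-m_0)_+)$ does not increase when $b$ is doubled. It is continuous in $\omega$, and it tends to zero for each $\omega\in\cG$ by Theorem~\ref{thm:rigid}. By Dini's theorem the convergence is uniform on $\cG$. Hence every limit law of $\bN_0$, along $b\to\infty$ and states in $\cG$, is supported in the ball of radius $m_0$. Its second moment is at least $m_0^2$, so it is supported on the sphere.
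\end{proof}

\section{Twisted fields and their Dirichlet forms}\label{sec:twist}

In this section we examine how a Gibbs state responds to weak fields of varying direction. Let $\beta\ge1$ and $0<h\le1$. Let $\omega$ be a limit point, as $L\to\infty$, of the Gibbs states of $H_\Lambda-hN^1_\Lambda$. It is invariant under translations and under rotations about the first axis.

\subsection{The equal-time generating function}

For $f\in\ell^1(\Z^d;\CC^3)$, put
\[
 X(f)=\sum_rf_r\cdot\bN_r=\sum_r\bar f_r\cdot N_r,\qquad
 Z(f)=\omega(e^{X(f)}),\qquad F=\log Z.
\]
The first formula defines the block average $\bar f$ of $f$. The function $Z$ is entire, and it is positive at real $f$. Let $m_r(f)\in\CC^3$ be the gradient of $F$ with respect to $f_r$, and let $\partial^\pm_r$ denote the derivative with respect to $f^\pm_r$. Thus $\partial^\pm_rF=m^1_r\pm\im m^2_r$. Write $\Delta_\vartheta$ for the closed sector $\{|\arg z|\le\vartheta\}$, including $0$.

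\begin{prop}[Lee--Yang properties of $F$]\label{prop:F}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $f$ is planar and that $e^{\pm\im\varphi}f^\pm_r\in\Delta_\vartheta$ for all $r$, where $|\varphi|,\vartheta<\pi/2$. Then $Z(f)\ne0$. If $\varphi=0$, then also $\re\partial^\pm_rF(f)\ge0$.
\item If $f$ is planar and all $f_r^\pm$ lie in $\Delta_{1/2}$, then $\re(\partial_r^\pm)^2F(f)\le0$.
\item Let $f$ be real. If $e\in\R^3$ satisfies $e^1\ge0$ and $e\cdot f_r\ge0$ for all $r$, then $e\cdot m_r(f)\ge0$ for all $r$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), rotate all spins by the angle $\varphi$ about the third axis. The static field remains admissible, and the fields $z\bar f_r$ become admissible for $z$ in an open sector around the positive axis. By Lemma~\ref{lem:LY} and the Trotter formula, $z\mapsto Z(zf)$ is a locally uniform limit of functions with no zero in this sector. It is entire and equals $1$ at the origin, so Hurwitz's theorem gives $Z(f)\ne0$. The inequality follows from Duhamel's formula for the derivative of $e^{X(f)}$ and from \eqref{eq:ratio}. The same inequality proves (iii), after a rotation that takes the direction of $e$ to $e_1$.

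For (ii), regard $Z$ as a function of $z=f^+_r$ alone. By (i) with $\varphi=\pm1$ and $\vartheta=3/2$, its zeros $z_j$ lie in $-\Delta_{\pi/4}\setminus\{0\}$. The function has exponential type, so Hadamard's theorem gives
\[
 (\partial_r^+)^2F=-\sum_j(z-z_j)^{-2}.
\]
Each $z-z_j$ lies in $\Delta_{\pi/4}$, which proves the claim. The variable $f^-_r$ is treated in the same way.
\end{proof}

\subsection{Weak real fields}

For real $f$, define the state
\[
 \omega_f(O)=\omega\bigl(e^{X(f)/2}Oe^{X(f)/2}\bigr)/Z(f).
\]

\begin{lem}[Approximate convexity]\label{lem:convex}
Let $f,f'$ be real, with $\|\bar f\|_\infty,\|\bar f'\|_\infty\le\sigma\le1$. Then
\begin{equation}\label{eq:tilt}
 F(f')-F(f)=\log\omega_f\bigl(e^{X(f'-f)+Y}\bigr),\qquad
 Y=Y^*,\quad\|Y\|\le C\sigma\|f'-f\|_1.
\end{equation}
Moreover, $|m_r(f)-\omega_f(\bN_r)|\le C\sigma$, and
\begin{equation}\label{eq:convex}
 F(f')-F(f)\ge\sum_r(f'_r-f_r)\cdot m_r(f)-C\sigma\|f'-f\|_1.
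\end{equation}
\end{lem}

\begin{proof}
The operators $X(f)$ and $X(f')$ are sums of even one-site terms $X_x$ and $X_x'$. The difference
\[
 \log(e^{-X_x/2}e^{X'_x}e^{-X_x/2})-(X'_x-X_x)
\]
is smooth in the two fields, vanishes when they coincide, and has zero derivative at the origin. Its norm is therefore at most $C\sigma\|X'_x-X_x\|$. Summing over $x$ proves \eqref{eq:tilt}. Jensen's inequality then gives \eqref{eq:convex} with $\omega_f(\bN_r)$ in place of $m_r(f)$. Varying $f_r$ infinitesimally in all directions gives the bound on their difference, and hence \eqref{eq:convex}.
\end{proof}

Let $|r|$ denote the maximum norm, and let $B_R=\{|r|\le R\}$ for integers $R\ge1$. For a set $\Gamma$ of cells, let $\cF_\Gamma$ be the free-energy functional of $H_\Gamma-hN^1_\Gamma$ at inverse temperature $\beta$, with free boundary conditions.

\begin{lem}[Local equilibrium]\label{lem:local}
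If $f$ is real and $\|f\|_\infty\le1$, then
\[
 \cF_{B_R}(\omega_f)\le\min\cF_{B_R}+C(\|f\|_1+R^{d-1}).
\]
\end{lem}

\begin{proof}
By approximation, it suffices to treat a finitely supported $f$ on a large torus. Let $\rho$ be the Gibbs state of $H'=H_\Lambda-hN^1_\Lambda$, and write $X=X(f)$. The density matrices
\[
 \rho_f=e^{X/2}\rho\,e^{X/2}/Z,\qquad\rho'=\rho^{1/2}e^X\rho^{1/2}/Z
\]
have the same spectrum, and hence the same entropy. Their energies differ by
\[
 \Tr\rho_f(H'-e^{-X/2}H'e^{X/2}),
\]
whose modulus is at most $C\|f\|_1$. Since $\rho'\le e^{2\|X\|}\rho$, the relative entropy of $\rho'$ with respect to $\rho$ is at most $2\|X\|$. Thus $\cF_\Lambda(\rho_f)\le\min\cF_\Lambda+C\|f\|_1$.

Now remove the hopping across the boundary of $B_R$, at a cost $CR^{d-1}$. The minimal free energy becomes additive. By subadditivity of the entropy, the free energy of $\rho_f$ is at least the sum of those of its two restrictions. The claim follows.
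\end{proof}

We shall average with the weights
\[
 \chi_R(r)=\min\{1,(R/|r|)^{d+1}\},\qquad V_R=\|\chi_R\|_1,\qquad
 \av{\phi}_R=V_R^{-1}\sum_r\chi_R(r)\phi_r.
\]
This average is a mixture of uniform averages over cubes $B_{R'}$ with $R'\ge R$. For integers $\lambda\ge1$ and $|z|\le\lambda'R$,
\begin{equation}\label{eq:chi}
 |B_R|\le V_R\le C|B_R|,\qquad
 \av{1_{\{|r|>\lambda R\}}}_R\le\frac C\lambda,\qquad
 \chi_{\lambda R}(\cdot-z)\le(\lambda+\lambda')^{d+1}\chi_R.
\end{equation}

Suppose that $|f_r|\le g\chi_R(r)$ with $g\le1$. By Lemma~\ref{lem:local}, the $\chi_R$-average of the translates of $\omega_f$ has energy per cell at most $e_0+C(g+R^{-1}+h+\beta^{-1})$. It is invariant under unit translations up to $C/R$. When these four parameters tend to zero, its limit points therefore belong to $\cG$. By compactness, for each $b$ we can choose $0<\sigma_b\le\min\{1/b,m_0/2\}$ such that
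\begin{equation}\label{eq:sphere}
 \bigl\langle\omega_f\bigl((|\bN_r|^2-m_0^2)^2\bigr)\bigr\rangle_R\le\delta_b+b^{-1}
\end{equation}
whenever $\beta^{-1},h,R^{-1}\le\sigma_b$ and $|f_r|\le\sigma_b\chi_R(r)$.

\subsection{The cost of a twist}

A \emph{weight} is a summable function $w:\Z^d\to(0,1]$. Put $\bu(a)=(\cos a,\sin a,0)$. For bounded real $\theta$, let $w\bu(\theta)$ be the field $r\mapsto w_r\bu(\theta_r)$, and define
\[
 J_w(\theta)=F(we_1)-F(w\bu(\theta)),\qquad
 Q_w(\theta)=\frac{d^2}{da^2}J_w(a\theta)\Big|_{a=0}.
\]

\begin{lem}[Dirichlet property]\label{lem:dirichlet}
For $\|\theta\|_\infty\le1$ and $|a|\le1/2$,
\begin{equation}\label{eq:taylor}
 \bigl|J_w(a\theta)-\tfrac12a^2Q_w(\theta)\bigr|\le Ca^4\|w\|_1.
\end{equation}
The quadratic forms $Q_w$ have the following properties, with $C_0$ depending only on the model.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $Q_w(\theta(\cdot+z))=Q_{w(\cdot-z)}(\theta)$ for $z\in\Z^d$.
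\item $Q_w(\phi\circ\theta)\le Q_w(\theta)$ if $\phi$ is $1$-Lipschitz and $\phi(0)=0$.
\item $0\le Q_w(\theta)\le C_0\sum_rw_r\theta_r^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The field $w\bu(z\theta)$ has components $f^\pm_r=w_re^{\mp\im z\theta_r}/2$. By Proposition~\ref{prop:F}(i), the functions $\partial^\pm_rF$ are holomorphic in $|z|<1$ and have nonnegative real parts. They are bounded by $C$ at $z=0$, and hence on $|z|\le3/4$. On this disc, therefore,
\[
 |J_w(z\theta)|\le C\sum_rw_r|\theta_r|.
\]
Rotation by $\pi$ about the first axis shows that $J_w$ is even, so Cauchy's estimate gives \eqref{eq:taylor}.

Since $F$ is smooth on real $\ell^1$, we can write $Q_w(\theta)=\sum_{r,r'}Q_{rr'}\theta_r\theta_{r'}$ with an absolutely summable symmetric matrix. Cauchy's estimate for $\theta=1_{\{r\}}$ gives $Q_{rr}\le Cw_r$.

Suppose that $\theta$ attains a nonnegative maximum at $r$. For small $a>0$, apply Proposition~\ref{prop:F}(iii) to $f=w\bu(a\theta)$ and $e=(\sin a\theta_r,-\cos a\theta_r,0)$. It shows that the derivative of $J_w$ in the $r$th variable, which is $w_r\,e\cdot m_r(f)$, is nonnegative at $a\theta$. Dividing by $a$ and letting $a\to0$, we obtain $\sum_{r'}Q_{rr'}\theta_{r'}\ge0$. The choices $\theta=-1_{\{r'\}}$ and $\theta=1$ show that the off-diagonal entries are nonpositive and that the row sums $k_r$ are nonnegative. Thus
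\[
 Q_w(\theta)=\frac12\sum_{r\ne r'}|Q_{rr'}|(\theta_r-\theta_{r'})^2+\sum_rk_r\theta_r^2
 \le2\sum_rQ_{rr}\theta_r^2.
\]
This proves (D2) and (D3). Property (D1) is the translation invariance of $\omega$.
\end{proof}

On very large scales the static field fixes the direction, so even a constant twist is costly.

\begin{lem}[The largest scales]\label{lem:top}
For fixed $\omega$ and $b$, we have $Q_{g\chi_R}(1)/(gV_R)\to\omega(N^1)$ as $R\to\infty$ and $g\to0$.
\end{lem}

\begin{proof}
Let $|f_r|\le g\chi_R(r)$, and let $v$ be a real vector. Lemma~\ref{lem:local} and the Gibbs variational principle on cubes give, uniformly in $f$,
\[
 \limsup\,\av{v\cdot m_r(f)}_R\le p^{\rm st}_\beta(|he_1+v|)-p^{\rm st}_\beta(h).
\]
The right side is differentiable at $v=0$, with gradient $\omega(N^1)e_1$. Hence $\av{m_r(f)}_R\to\omega(N^1)e_1$. Integrating along a ray gives $F(g\chi_R\bu(a))/(gV_R)\to\omega(N^1)\cos a$. Now use \eqref{eq:taylor} and let $a\to0$.
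\end{proof}

\subsection{Relaxation of a twist}

We call $\omega$ \emph{$b$-good} if
\[
 \beta^{-1}\le\sigma_b,\qquad h\le\sigma_b,\qquad\omega(N^1)\ge m_0-\sigma_b.
\]
In this subsection, $o(1)$ denotes a quantity that tends to zero as $b\to\infty$. The convergence is uniform over $b$-good states, $R\ge1/\sigma_b$, $0<g\le\sigma_b$, and the fields and profiles under consideration.

By \eqref{eq:sphere} and Lemma~\ref{lem:convex}, $\av{(|m_r(f)|-m_0)_+}_R=o(1)$ whenever $|f_r|\le\sigma_b\chi_R(r)$. Integrating along a ray gives an upper bound on $F(we_1)$. Jensen's inequality gives the lower bound $\omega(N^1)\|w\|_1$. Thus
\begin{equation}\label{eq:aligned}
 F(we_1)=m_0\|w\|_1+o(1)\,gV_R,\qquad w\le g\chi_R.
\end{equation}

The next lemma says that a twist cannot shorten the magnetization by producing a mixture of directions.

\begin{lem}[Twisting preserves the length]\label{lem:pure}
Fix $0<a<1/2$. For $\|\theta\|_\infty\le1$,
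\[
 \Bigl\langle\bigl|\,|m_r(g\chi_R\bu(a\theta))|-m_0\bigr|\Bigr\rangle_R=o(1).
\]
\end{lem}

\begin{proof}
Write $f(z)=g\chi_R\bu(z\theta)$.

\step{Step 1: reduction to one block.}
By \eqref{eq:convex} with $f'=0$ and by \eqref{eq:aligned}, we have $\av{m^1_r(f(0))}_R\ge m_0-o(1)$. Combine this with \eqref{eq:sphere} and Markov's inequality. Outside a set of cells of relative $\chi_R$-weight $o(1)$,
\begin{equation}\label{eq:goodcell}
 \omega_{f(0)}(|\bN_r-m_0e_1|^2)=o(1),\qquad
 \omega_{f(a)}(|\bN_r|^2)=m_0^2+o(1).
\end{equation}
Take any sequence of parameters with $b\to\infty$, and cells $r$ satisfying \eqref{eq:goodcell}. Let $\rho$ be a limit law of $\bN_r$ in the states $\omega_{f(a)}$. It suffices to show that $\rho$ is a point mass, because then $|m_r(f(a))|\to m_0$ along the subsequence.

Put $\Phi(v)=\log\int e^{v\cdot n}\rho(dn)$. The block average of the field $v1_{\{r\}}$ is bounded by $|v|b^{-d}$. Hence \eqref{eq:tilt} gives $F(f(a)+v1_{\{r\}})-F(f(a))\to\Phi(v)$ for every real $v$. By \eqref{eq:convex}, every limit point of the gradients is a subgradient of $\Phi$. Thus
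\begin{equation}\label{eq:grad}
 m_r(f(a)+v1_{\{r\}})\to\nabla\Phi(v).
\end{equation}
In the same way, the first relation in \eqref{eq:goodcell} gives $m_r(f(0)+v1_{\{r\}})\to m_0e_1$.

\step{Step 2: the planar components.}
For complex planar $v$, consider
\[
 G^\pm(z,v^+,v^-)=\partial^\pm_rF(f(z)+v1_{\{r\}})
\]
on the connected domain where $|z|<1/2$ and $v^\pm$ lie in the interior of $\Delta_{1/2}$. These functions have nonnegative real parts and are bounded at $(0,1,1)$. Along a subsequence they converge locally uniformly. We use the same notation for the limits.

By Step~1, $G^\pm(0,v^+,v^-)=m_0$ when $v^-=\overline{v^+}$, and hence for all $v^\pm$. The holomorphic function $\partial G^+/\partial v^+$ therefore vanishes at an interior point. Its real part is nonpositive by Proposition~\ref{prop:F}(ii), so it vanishes identically. The same holds for $\partial G^-/\partial v^-$.

Thus, for fixed $z$, the function $G^+$ depends only on $v^-$, and $G^-$ only on $v^+$. Since $\partial G^+/\partial v^-=\partial G^-/\partial v^+$, both are affine. At $z=a$ they are bounded for $v^+=v^->0$ by \eqref{eq:grad}, so they are constant. Hence the planar Hessian of $\Phi$ vanishes at $e_1$. This means that $(n^1,n^2)$ is constant $\rho$-almost surely.

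\step{Step 3: the third component.}
For $\delta,\lambda>0$, take $v=\lambda(1,0,\pm\delta)$ and $e=(\delta,0,\mp1)$. Proposition~\ref{prop:F}(iii) applies to $f(a)+v1_{\{r\}}$, and \eqref{eq:grad} gives
\[
 \pm\partial_3\Phi(v)\le\delta\,\partial_1\Phi(v)\le C\delta.
\]
Since $n^1$ is constant, the left side tends to the essential supremum of $\pm n^3$ as $\lambda\to\infty$. Letting $\delta\to0$, we conclude that $n^3=0$ almost surely.
\end{proof}

Write $\nabla_y\theta=\theta(\cdot+y)-\theta$ for $y\in\Z^d$. We now show that the profile actually followed by the spins can be imposed by much stronger fields at almost no further cost.

\begin{prop}[Relaxation]\label{prop:relax}
Let $0<\varepsilon<1$ and let $b$ be sufficiently large. Put $R_0=1/\sigma_b$ and $g_0=\varepsilon\sigma_b$. Then every $b$-good state has the following property.
\begin{enumerate}[label=\textup{(D4)}]
\item For $R\ge R_0$, $0<g\le g_0$, and $\|\theta\|_\infty\le1$, there is a profile $\theta'$ with $\|\theta'\|_\infty\le1$ such that $\av{|\nabla_y\theta'|^2}_R\le\varepsilon$ for $|y|\le1$, and
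\[
 Q_w(\theta')+m_0gV_R\av{(\theta-\theta')^2}_R
 \le Q_{g\chi_R}(\theta)+\varepsilon gV_R
\]
for every weight $w\le\varepsilon^{-1}g\chi_R$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small $a>0$ and put $f=g\chi_R\bu(a\theta)$. By Proposition~\ref{prop:F}(iii), $m_r(f)$ lies in every closed half-space through the origin that contains both $\bu(a)$ and $\bu(-a)$. It therefore lies in the cone spanned by these vectors, and we can write
\[
 m_r(f)=|m_r(f)|\,\bu(a\theta'_r),\qquad|\theta'_r|\le1.
\]
Lemma~\ref{lem:pure} gives $\av{|m_r(f)-m_0\bu(a\theta'_r)|}_R=o(1)$. Since $\bN_r$ is a block average, $|m_{r+y}(f)-m_r(f)|\le C/b$ for $|y|\le1$. Using \eqref{eq:chi} to shift the weights, we obtain $\av{|\nabla_y\theta'|^2}_R=o(1)$.

Next apply \eqref{eq:convex} with $f'=w\bu(a\theta')$. With $a$ and $\varepsilon$ fixed,
\[
 F(f')-F(f)\ge m_0\|w\|_1-m_0gV_R\av{\cos a(\theta-\theta')}_R-o(1)\,gV_R.
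\]
By \eqref{eq:aligned}, used with $g/\varepsilon$ in place of $g$, this becomes
\[
 J_w(a\theta')+m_0gV_R\av{1-\cos a(\theta-\theta')}_R
 \le J_{g\chi_R}(a\theta)+o(1)\,gV_R.
\]
Multiply by $2/a^2$ and use \eqref{eq:taylor}. We obtain the inequality in (D4) with the error $(Ca^2/\varepsilon+o(1)/a^2)\,gV_R$. It suffices to choose first $a$ small and then $b$ large.
\end{proof}

\section{Propagation through the scales}\label{sec:scales}

This section uses only the properties (D1)--(D4). The error in (D4) does not decay with the scale, so it must not be allowed to accumulate. We prevent this by superposing random translates of a profile and folding the result with a periodic function. The folding plays the role of the inequality $1-\cos nx\le n^2(1-\cos x)$ in the Fourier approach to the transience of random walks \cite{CF}.

\begin{prop}[Pinning on all scales]\label{prop:pin}
Let $d\ge3$. There are $c,\varepsilon>0$, depending only on $d,m_0,C_0$, with the following property. Suppose that a family $(Q_w)$ satisfies \textup{(D1)--(D4)} with this $\varepsilon$, some $R_0$, and some $g_0\le\varepsilon$. Suppose also that
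\begin{equation}\label{eq:top}
 \liminf_{R\to\infty,\ g\to0}\frac{Q_{g\chi_R}(1)}{gV_R}\ge\frac{m_0}2.
\end{equation}
Then there is $R_1$, depending only on $d,m_0,C_0,R_0,g_0$, such that
\[
 Q_{\tau\chi_R/V_R}(1)>c\tau\qquad\text{for all }R\ge R_1\text{ and }0<\tau\le R^{1/4}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:chi}, we can fix an integer $\kappa\ge2$ such that $\av{1_{\{|r|>(\kappa-1)R\}}}_R\le10^{-3}$ for all $R$. Put
\[
 A=2^{d+5}/m_0,\qquad C_1=4A(2\kappa)^d,\qquad D=\bigl(16(2\kappa)^d\bigr)^2.
\]
We require $\varepsilon\le\min\{1/100,1/(50A)\}$. Finitely many further conditions on $\varepsilon$ will appear, each depending only on $d,m_0,C_0$. The inequality to be propagated is
\begin{equation}\label{eq:P}
 \av{|\nabla_y\theta|^2}_R\le\frac1{32}+A\,\frac{Q_{g\chi_R}(\theta)}{gV_R}
 \qquad\text{for all }\|\theta\|_\infty\le1.
\end{equation}

\step{Step 1: removal of the additive term.}
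Suppose that \eqref{eq:P} holds for given $R$ and $y$, with $g=g'$. Let $\theta'$ be bounded, with $Q_{g'\chi_R(\cdot-z)}(\theta')\le q$ for all $z\in B_{2\kappa R}$. We claim that
\begin{equation}\label{eq:amp}
 v:=\sum_{r\in B_{\kappa R}}|\nabla_y\theta'(r)|^2\le C_1q/g'.
\end{equation}
Assume $v>0$. With independent standard Gaussian variables $\gamma_z$, set
\[
 \Theta=v^{-1/2}\sum_{z\in B_{2\kappa R}}\gamma_z\,\theta'(\cdot+z),\qquad
 \theta_1=\tfrac12\sin\Theta,\qquad\theta_2=\tfrac12(1-\cos\Theta).
\]
For $r\in B_{\kappa R}$, the Gaussian variable $\nabla_y\Theta(r)$ has variance at least one. Since $|\nabla_y\theta_1|^2+|\nabla_y\theta_2|^2=\frac12(1-\cos\nabla_y\Theta)$,
\[
 \mathbb E\av{|\nabla_y\theta_1|^2+|\nabla_y\theta_2|^2}_R
 \ge\frac{0.999}2(1-e^{-1/2})\ge\frac3{16}.
\]
On the other hand, (D2), the independence of the $\gamma_z$, and (D1) give
\[
 \mathbb E\bigl[Q_{g'\chi_R}(\theta_1)+Q_{g'\chi_R}(\theta_2)\bigr]
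 \le\tfrac12\,\mathbb E\,Q_{g'\chi_R}(\Theta)
 \le\frac{|B_{2\kappa R}|\,q}{2v}\le\frac{(2\kappa)^dV_R\,q}{2v}.
\]
Applying \eqref{eq:P} to $\theta_1$ and $\theta_2$, we get $\frac18\le A(2\kappa)^dq/(2vg')$. This is \eqref{eq:amp}.

\step{Step 2: induction on the distance.}
Fix $R\ge R_0$. We show by induction on $j\ge0$ that \eqref{eq:P} holds whenever
\[
 |y|\le\min\{D^j,R\},\qquad g\le g_0D^{-5j/2}.
\]
Given $\theta$, take $\theta'$ from (D4) and put $q=Q_{g\chi_R}(\theta)+\varepsilon gV_R$. For $|y|\le R$, \eqref{eq:chi} and (D4) give
\begin{equation}\label{eq:split}
 \av{|\nabla_y\theta|^2}_R
 \le2\av{|\nabla_y\theta'|^2}_R+2^{d+4}\av{(\theta-\theta')^2}_R
 \le2\av{|\nabla_y\theta'|^2}_R+\frac A2\,\frac q{gV_R}.
\end{equation}
For $j=0$, the first term on the right is at most $2\varepsilon$, and \eqref{eq:P} follows.

Suppose that the assertion holds for $j-1$, and put $g'=D^{5/2}g$. If $\varepsilon^{-1}\ge D^{5/2}(1+2\kappa)^{d+1}$, then (D4) applies to all the weights $g'\chi_R(\cdot-z)$ in Step~1. Thus \eqref{eq:amp} holds for every displacement of norm at most $\min\{D^{j-1},R\}$. Write $y$ as a sum of $D$ such displacements, with all partial sums in $B_R$. Use the Cauchy--Schwarz inequality on $B_{(\kappa-1)R}$, and the bound $|\nabla_y\theta'|\le2$ outside it. We find
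\[
 \av{|\nabla_y\theta'|^2}_R\le\frac{D^2C_1q}{g'V_R}+0.004
 =\frac A4\,\frac q{gV_R}+0.004.
\]
Insert this in \eqref{eq:split}. Since $0.008+A\varepsilon\le1/32$, the induction is complete. In particular,
\begin{equation}\label{eq:allY}
 \text{\eqref{eq:P} holds for all }|y|\le R,\text{ provided that }R\ge R_0
 \text{ and }g\le g_0(DR)^{-5/2}.
\end{equation}

\step{Step 3: a cheap rotation remains cheap on the next scale.}
Choose $0<c\le\min\{1/2,m_0/4\}$ such that $2cV_R/m_0\le|B_R|/16$ for all $R$, and require $\varepsilon\le c$. Put $\widehat R=2^{20}R$. We claim that, for $R\ge R_1$ and $\tau\le R^{1/4}$,
\begin{equation}\label{eq:free}
 Q_{\tau\chi_R/V_R}(1)\le c\tau
 \quad\Longrightarrow\quad
 Q_{32\tau\chi_{\widehat R}/V_{\widehat R}}(1)\le32c\tau.
\end{equation}
Fix an integer $\lambda\ge2^{20}$ such that $\av{1_{\{|r|>\lambda R\}}}_{\widehat R}\le c/(128C_0)$ for all $R$, and set
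\[
 \delta=\min\{2c/m_0,\ c/(32C_0)\},\qquad D'=1+2^dC_1/\delta,\qquad g=\tau/V_R.
\]
Since $d\ge3$, we have $g\le R^{-11/4}$. Hence we can choose $R_1\ge R_0$ so that
\begin{equation}\label{eq:dim}
 D'g\le g_0(2\lambda DR)^{-5/2}\qquad\text{for }R\ge R_1.
\end{equation}
This is the only use of the dimension.

Assume the left side of \eqref{eq:free}, and apply (D4) to $\theta=1$. The resulting profile satisfies
\begin{equation}\label{eq:prof}
 \sum_{B_R}(1-\theta')^2\le\frac{|B_R|}{16},\qquad
 Q_w(\theta')\le2c\tau\quad\text{for }w\le\varepsilon^{-1}g\chi_R.
\end{equation}
Require $\varepsilon^{-1}\ge D'(2\lambda+4\kappa\lambda)^{d+1}$. By \eqref{eq:chi}, \eqref{eq:allY}, and \eqref{eq:dim}, Step~1 then applies on the scale $2\lambda R$, with $g'=D'g$ and $q=\tau$, for every $|y|\le2\lambda R$. Let $\bar\theta$ be the mean of $\theta'$ on $\Gamma=B_{\lambda R}$. Summing \eqref{eq:amp} over $y$ gives
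\[
 \sum_\Gamma(\theta'-\bar\theta)^2
 =\frac1{2|\Gamma|}\sum_{r,r'\in\Gamma}(\theta'_r-\theta'_{r'})^2
 \le\frac{2^dC_1V_R}{D'}\le\delta V_R.
\]
Since $\delta V_R\le|B_R|/16$, comparison with \eqref{eq:prof} on $B_R$ yields $\bar\theta\ge1/2$.

Let $w=32\tau\chi_{\widehat R}/V_{\widehat R}$. If $\varepsilon^{-1}\ge32\cdot2^{20(d+1)}$, then \eqref{eq:prof} applies to $w$. Moreover, (D3) gives
\[
 Q_w(\theta'-\bar\theta)\le32C_0\tau\Bigl(\delta+\frac{4c}{128C_0}\Bigr)\le2c\tau.
\]
Therefore
\[
 \tfrac14Q_w(1)\le Q_w(\bar\theta)\le2Q_w(\theta')+2Q_w(\theta'-\bar\theta)\le8c\tau,
\]
which proves \eqref{eq:free}.

\step{Step 4: iteration.}
Since $32\tau\le\widehat R^{1/4}$, the implication \eqref{eq:free} can be repeated indefinitely. Along the iteration $R\to\infty$ and $g\to0$, while $Q_{g\chi_R}(1)/(gV_R)\le c\le m_0/4$. This contradicts \eqref{eq:top}. The left side of \eqref{eq:free} is therefore impossible.
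\end{proof}

\section{The low-temperature limit and proof assembly}\label{sec:assembly}

We now compare Proposition~\ref{prop:pin} with the distribution of the magnetization in the limit $\beta\to\infty$.

\subsection{Lee--Yang measures on a sphere}

\begin{lem}[Smoothness of the limiting direction]\label{lem:smooth}
Let $\rho$ be a probability measure on the sphere of radius $m_0$. Assume that it is invariant under rotations about the first axis and that $\gamma:=\int n^1d\rho<m_0$. Suppose that
\[
 G(z)=\int e^{z(n^1+\im n^2)}\rho(dn)
\]
has no zeros outside $(-\infty,0)$, and that $\re(G'/G)\ge0$ on $(0,\infty)$. Then
\[
 Q(\tau):=-\frac{d^2}{da^2}\log\int e^{\tau\bu(a)\cdot n}\rho(dn)\Big|_{a=0}
\]
remains bounded as $\tau\to\infty$.
\end{lem}

\begin{proof}
By Hadamard's theorem, $G(z)=e^{\gamma z}\prod_j(1+r_jz)e^{-r_jz}$ with $r_j>0$. Hence, for $z>0$,
\[
 0\le\frac{G'(z)}{G(z)}=\gamma-\sum_j\frac{r_j^2z}{1+r_jz}.
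\]
Letting $z\to\infty$ gives $\sum_jr_j\le\gamma$. Thus $G(z)=e^{(\gamma-\sum r_j)z}\prod_j(1+r_jz)$, and comparison of Taylor coefficients shows that $0\le G^{(l)}(0)\le\gamma^l$.

Laplace's formula for the Legendre polynomials reads
\[
 P_l(\cos\vartheta)=\frac1{2\pi}\int_0^{2\pi}(\cos\vartheta+\im\sin\vartheta\cos\varphi)^l\,d\varphi.
\]
By axial symmetry, therefore,
\[
 c_l:=\int P_l(n^1/m_0)\,\rho(dn)=m_0^{-l}G^{(l)}(0)\in[0,(\gamma/m_0)^l].
\]
It follows that $\rho$ has the smooth density $\phi(n)=\sum_l(2l+1)c_lP_l(n^1/m_0)$ with respect to the normalized surface measure $dn$. Moreover, $\phi(m_0e_1)\ge1$.

Let $\mathcal R_a$ be the rotation by $a$ about the third axis. The integral in $Q(\tau)$ equals $\int e^{\tau n^1}\phi(\mathcal R_an)\,dn$. After division by $\int e^{\tau n^1}dn$, its first two derivatives in $a$ are bounded uniformly in $\tau$. Its value at $a=0$ tends to $\phi(m_0e_1)>0$. The assertion follows.
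\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c$ and $\varepsilon$ from Proposition~\ref{prop:pin}, and let $b$ be so large that Proposition~\ref{prop:relax} applies. We first prove that
\begin{equation}\label{eq:goal}
 \liminf_{\beta\to\infty}m^{\rm st}(\beta)\ge m_0-\sigma_b.
\end{equation}
Suppose instead that $m^{\rm st}(\beta_k)<m_0-\sigma_b$ along a sequence $\beta_k\to\infty$.

\step{Step 1: tuning the field.}
The variational principle gives $p^{\rm st}_\beta(h)-p^{\rm st}_\beta(0)\ge m_0h-C/\beta$. By convexity, the derivative at $h$ is at least $m_0-C/(\beta h)$. This derivative is continuous for $h>0$ by Lemma~\ref{lem:analytic}. Hence there are fields $0<h_k\le C/(\sigma_b\beta_k)$, and limiting Gibbs states $\omega_k$ at $(\beta_k,h_k)$, such that
\[
 \omega_k(N^1)=m_0-\sigma_b.
\]
For large $k$ these states are $b$-good. By Lemmas~\ref{lem:dirichlet} and~\ref{lem:top} and Proposition~\ref{prop:relax}, they satisfy the hypotheses of Proposition~\ref{prop:pin}, with constants independent of $k$. Writing $N^{(R)}=\av{\bN_r}_R$, we obtain
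\begin{equation}\label{eq:pinned}
 -\frac{d^2}{da^2}\log\omega_k\bigl(e^{\tau\bu(a)\cdot N^{(R)}}\bigr)\Big|_{a=0}>c\tau,
 \qquad R\ge R_1,\quad0<\tau\le R^{1/4}.
\end{equation}

\step{Step 2: passage to the limit.}
Along a subsequence, $\omega_k$ converges to some $\omega\in\cG$. Let $\rho$ be the distribution of the staggered magnetization in the ergodic decomposition of $\omega$. Then
\[
 \lim_{R\to\infty}\lim_{k\to\infty}\omega_k\bigl(e^{v\cdot N^{(R)}}\bigr)
 =\int e^{v\cdot n}\rho(dn),
\]
and both limits are locally uniform in $v\in\CC^3$. By Theorem~\ref{thm:rigid}, $\rho$ is supported on the sphere of radius $m_0$. It is axially symmetric, and $\int n^1d\rho=m_0-\sigma_b$.

Apply Proposition~\ref{prop:F}(i) to $f^+=z\chi_R/V_R$ and $f^-=0$, with $\varphi=-\frac12\arg z$. Together with Hurwitz's theorem, this verifies the remaining hypotheses of Lemma~\ref{lem:smooth}. Thus $Q(\tau)$ is bounded as $\tau\to\infty$. But \eqref{eq:pinned} gives $Q(\tau)\ge c\tau$ for every $\tau>0$. This contradiction proves \eqref{eq:goal}.

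\step{Step 3: the two magnetizations.}
Since $\sigma_b\to0$, we have $\liminf m^{\rm st}(\beta)\ge m_0$. Limit points of zero-field equilibrium states belong to $\cG$, so Theorem~\ref{thm:rigid} gives
\[
 \limsup_{\beta\to\infty}m^{\rm st}(\beta)\le m_0,\qquad
 \limsup_{\beta\to\infty}m^{\rm un}(\beta)\le\nu.
\]
Let $\omega^+_\beta$ be a limit point of the limiting Gibbs states at $(\beta,h)$ as $h\downarrow0$. It is a zero-field equilibrium state, and $\omega^+_\beta(N^1)=m^{\rm st}(\beta)\to m_0$. Applying \eqref{eq:relation} to its limit points as $\beta\to\infty$, we find $\omega^+_\beta(M^1)\to\nu$. Since $m^{\rm un}(\beta)\ge\omega_\beta^+(M^1)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sc}]
By axial symmetry, the vectors $\omega^+_\beta(M)$ and $\omega^+_\beta(N)$ point along $e_1$. Rotate this state so that they point along $(\sin\vartheta_\beta,0,\cos\vartheta_\beta)$, where $\vartheta_\beta\in(0,\pi)$ is determined by
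\[
 |\cA|+|\cB|+2\,\omega^+_\beta(M^1)\cos\vartheta_\beta=\varrho.
\]
This is possible for large $\beta$, because $\omega^+_\beta(M^1)\to\nu$.

Now apply the Shiba transformation $c_{x\downarrow}\mapsto\eta_xc^*_{x\downarrow}$ \cite{Shiba}. It preserves the hopping and, up to a constant, reverses the sign of the interaction. It sends $2S^3_x$ to $n_x-1$ and $\psi^+_x$ to $c^*_{x\uparrow}c^*_{x\downarrow}$. We obtain an equilibrium state of the attractive model with $\varrho$ electrons per cell. Its pair amplitude per cell is $m^{\rm st}(\beta)\sin\vartheta_\beta$, which has the stated limit.
\end{proof}

\appendix
\section{Proof of the factorization lemma}\label{app}

We insert the factors of \eqref{eq:T} one cell at a time. The argument is an operator version of Dobrushin's inductive treatment of polymer partition functions \cite{Dobrushin}. Except for $s$, constants in this appendix may depend on $O$, the masks, and the $c_j$. They do not depend on $\Lambda$ or $\lambda$.

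\begin{proof}[Proof of Lemma~\ref{lem:factor}]
\emph{Step 1: the choice of $s$.}
For a time-dependent family of even local terms $\Phi_X(\tau)$, put
\[
 \|\Phi\|=\sum_{n\ge1}e^{2n}\sup_x\sum_{X\ni x,\ |X|=n}\sup_\tau\|\Phi_X(\tau)\|.
\]
Let $A$ be supported on $X_0$. The commutator $[\Phi_{X_k},\dots[\Phi_{X_1},A]\dots]$ vanishes unless each $X_j$ meets an earlier set. Put $n=\sum_{j=0}^k|X_j|$ and use $n^k\le k!\,e^n$. As in \cite[Theorem~6.2.4]{BR}, the norms of all $k$-fold commutators, each multiplied by $e^n$, sum to at most
\begin{equation}\label{eq:comm}
 e^{2|X_0|}\|A\|\,k!\,(2\|\Phi\|)^k.
\end{equation}
Let $\Phi^H$ consist of the terms of $H$, with each $\Pi_{x\sigma}$ counted separately. We set $s=(4\|\Phi^H\|+4)^{-1}$. Time-ordered integration contributes $s^k/k!$, so the commutator series converges geometrically, even with the factors $e^n$. This remains true after switching off any interaction terms and adding any translates of $-\lambda O$, provided that $\lambda$ is small.

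\step{Step 2: changing one label.}
Give each cell $r$ a label in $\{*,0,1,\dots,J\}$. The label $*$ adds $-\lambda O_r$ to $H_\Lambda$. The label $j\ge1$ switches off the interaction on $E_j+r$, and the label $0$ does nothing. Let $\cU(\bj)$ be the evolution over $[0,s]$ for the labelling $\bj$.

Changing the label at $r$ from $*$ to $j$ multiplies $\cU$ on the right by an operator $Y_r(\bj)$, where $\bj$ is the new labelling. This operator is the time-ordered exponential of a bounded local perturbation, conjugated by the evolution with the label $*$ at $r$. Expand it in nested commutators. A term whose supports have total size $n$ depends on at most $C'n$ labels. We group the terms according to the set $\Gamma\subset\Lambda\setminus\{r\}$ of cells on whose labels they can depend. By \eqref{eq:comm}, there are $\alpha>0$ and $B<\infty$ such that
\begin{equation}\label{eq:cluster}
 Y_r(\bj)=\sum_\Gamma Y_{r,\Gamma}(\bj),\qquad
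 \sum_\Gamma e^{\alpha|\Gamma|}\max_{\bj}\|Y_{r,\Gamma}(\bj)\|\le B.
\end{equation}
Here $Y_{r,\Gamma}$ depends only on the labels in $\Gamma\cup\{r\}$. When $j=0$, the perturbation is $\lambda O_r$. In that case $Y_r-1$ has such an expansion with $B\lambda$ in place of $B$.

\step{Step 3: summing over labels.}
Put $\gamma_0=1$ and $\gamma_j=\lambda\zeta c_j$ for $j\ge1$. For $S\subset\Lambda$ and a labelling $\bj$ of its complement, let
\[
 T_S(\bj)=\sum_{\bk\in\{0,\dots,J\}^S}\gamma_{\bk}\,\cU(\bj,\bk),\qquad
 \gamma_{\bk}=\prod_{r\in S}\gamma_{k_r}.
\]
By \eqref{eq:dyson}, $T_\Lambda=T$. For $S=\varnothing$ and all labels equal to $*$, we obtain $e^{-s(H_\Lambda-\lambda O_\Lambda)}$.

Fix $r\notin S$ and display its label separately. We prove by induction on $|S|$ that
\begin{equation}\label{eq:ind}
 T_S(\bj,j)=T_S(\bj,*)\,G_j,\qquad\|G_j\|\le B,\qquad\|G_0-1\|\le B\lambda.
\end{equation}
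For $S=\varnothing$ this follows from \eqref{eq:cluster}. Whenever \eqref{eq:ind} holds, we have
\[
 T_{S\cup\{r\}}(\bj)=T_S(\bj,*)\,G,\qquad G=\sum_j\gamma_jG_j=1+O(\lambda).
\]
Thus $G$ is invertible, and
\begin{equation}\label{eq:back}
 \gamma_jT_S(\bj,j)=T_{S\cup\{r\}}(\bj)\bigl(\delta_{j0}+O(\lambda)\bigr),
\end{equation}
with constants that depend only on $B$ and the $c_j$.

Assume \eqref{eq:ind} for all sets smaller than $S$. By \eqref{eq:cluster},
\[
 T_S(\bj,j)=\sum_\Gamma\ \sum_{\bk\in\{0,\dots,J\}^{S\cap\Gamma}}
 \gamma_{\bk}\,T_{S\setminus\Gamma}(\bj,*,\bk)\,Y_{r,\Gamma}(\bj,j,\bk).
\]
Apply \eqref{eq:back} successively to the cells of $S\cap\Gamma$. Each application involves a set smaller than $S$. We obtain
\[
 \gamma_{\bk}T_{S\setminus\Gamma}(\bj,*,\bk)=T_S(\bj,*)\,D_{\Gamma,\bk},\qquad
 \sum_{\bk}\|D_{\Gamma,\bk}-\delta_{\bk,\mathbf 0}\|\le(1+C''\lambda)^{|\Gamma|}-1.
\]
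For $j\ge1$, set $G_j=\sum_{\Gamma,\bk}D_{\Gamma,\bk}Y_{r,\Gamma}(\bj,j,\bk)$. Define $G_0-1$ by the same formula, using the expansion of $Y_r-1$. If $1+C''\lambda\le e^\alpha$, then \eqref{eq:cluster} proves \eqref{eq:ind}.

\step{Step 4: the first-order cancellation.}
For small $\lambda$ we have $(1+C''\lambda)^{|\Gamma|}-1=O(\lambda)e^{\alpha|\Gamma|}$. Hence $G_j$ differs from $Y_r(\bj,j,\mathbf 0)$ by $O(\lambda)$ for $j\ge1$, and by $O(\lambda^2)$ for $j=0$. Here $\mathbf 0$ denotes the zero labelling of $S$.

Now take all the labels in $\bj$ equal to $*$. The background Hamiltonian in $Y_r(\bj,j,\mathbf 0)$ then differs from $H_\Lambda$ only by translates of $-\lambda O$. The terms of the expansion that contain one of these carry an extra factor $\lambda$. Translating $r$ to the origin, we find
\[
 G=1-\lambda\int_0^sO(\tau)\,d\tau+\lambda\zeta\sum_{j=1}^Jc_jY_{E_j}
 +O(\lambda^2)+\lambda\,o(1),
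\]
where $o(1)$ tends to zero as $L\to\infty$. By \eqref{eq:approx}, $\|G-1\|\le2\lambda\delta$ for small $\lambda$ and large $L$. Adding the cells to $S$ one at a time expresses $X$ as a product of $|\Lambda|$ such factors. This proves the bounds on $X$ and $X^{-1}$.
\end{proof}

\end{document}
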